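\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}

\newcommand{\A}{\mathbf A}
\newcommand{\U}{\mathbf U}
\newcommand{\Ui}{\mathbf U^\imath}
\newcommand{\Ut}{\mathbf U^\theta}
\newcommand{\cU}{\mathcal U}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\I}{\mathbb I}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\bb}{\mathbf b}
\newcommand{\TT}{\mathbf T}
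\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title[Complex braid group symmetries]{Complex braid group symmetries on $\mathrm{i}$quantum groups of higher order and their modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Split iquantum groups and their relative braid group symmetries are extended from involutions to the stable gradings, of any order, of all simple Lie algebras. The algebra attached to a grading is a twisted cocenter of the bosonic extension of $\U^+$, with a product defined by moving two elements far apart. It has a PBW basis, and the braid group of Vinberg's little Weyl group, a complex reflection group, acts on it by automorphisms. For inner gradings we show that the kernel of this action is generated by a root of the full twist. If the fixed subalgebra is semisimple, the braid group also acts on a $q$-analogue of every simple module of the fixed subgroup. In order two we recover the symmetries of Wang and Zhang.
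\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

An iquantum group $\Ui$, in the sense of Letzter and Kolb \cite{Let99,Ko14}, quantizes the fixed subalgebra of an involution of a Lie algebra $\g$. Kolb and Pellegrini \cite{KP11} predicted that the braid group of the relative Weyl group acts on $\Ui$. Such actions were obtained from reflection functors by Lu and Wang \cite{LW21}, and from quasi $K$-matrices by Wang and Zhang \cite{WZ23,Z23}. In \cite{WZ25} they were extended to integrable modules over quasi-split iquantum groups. Later work treats super analogues \cite{SZ26}, monodromy \cite{BoM26} and categorification \cite{BSW26}.

All of this concerns automorphisms of order two. Vinberg \cite{V76} showed that much of the theory of symmetric pairs survives for an automorphism $\theta$ of any finite order $m$. The relative Weyl group is then replaced by the \emph{little Weyl group} $W_\theta$, which is a complex reflection group. The split symmetric pairs are replaced by the \emph{stable} gradings, classified in \cite{RLYG12}. Here are some examples, with $\g_0=\g^\theta$.
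\[
\begin{array}{c|ccccccc}
\text{type} & {}^3D_4 & F_4 & E_6 & {}^2E_6 & E_8 & E_8 & E_8\\ \hline
m & 3&3&3&4&3&4&5\\
\g_0 & \fsl_3 & \fsl_3^{2} & \fsl_3^{3} & \fsl_4\oplus\fsl_2 & \fsl_9 & \mathfrak{so}_{10}\oplus\fsl_4 & \fsl_5^{2}\\
W_\theta & G_4&G_5&G_{25}&G_8&G_{32}&G_{31}&G_{16}
\end{array}
\]
This suggests the following question.

\begin{quote}
\emph{Does $\g_0$ have a quantization on which, and on whose modules, the braid group of the complex reflection group $W_\theta$ acts?}
\end{quote}

The methods used for $m=2$ are not available when $m>2$. There is no Satake diagram from which to read off generators. Moreover, a complex braid group such as that of $G_{31}$ does not come with an Artin presentation to be checked in rank two.

\subsection{What is proved here?}

We construct such an algebra and such an action for every stable grading, and we obtain the action on modules whenever $\g_0$ is semisimple. No braid relation has to be verified, so the construction also gives a new explanation of the known symmetries in split type.

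Let $\Br$ be the Artin group of $\g$ and $\Delta$ its half twist. A stable grading determines a diagram automorphism $\sigma$ and an element $\bb\in\Br\cdot\sigma$ with $\bb^m=\Delta^2$; see \S\ref{sec:stable}. Let $\Br_\theta$ be the centralizer of $\bb$ in $\Br$. There is a natural homomorphism from the braid group of $W_\theta$ to $\Br_\theta$ \cite{BM97}. For inner gradings, that is, for $\sigma=1$, the two groups are isomorphic by a theorem of Bessis \cite[Theorem 12.4]{Be15}.

The group $\Br\rtimes\langle\sigma\rangle$ acts on the \emph{bosonic extension} $\A$ \cite{HL15,OP25,KKOP24}, an algebra built from copies of $\U^+$ indexed by $\Z$. Let $\rho$ be the automorphism of $\A$ given by $\bb$. Our algebra is the twisted cocenter
\begin{equation}\label{def:U}
\Ut=\A\big/\operatorname{span}\{ab-b\rho(a)\mid a,b\in\A\}.
\end{equation}
At first this is only a vector space. Write $[a]$ for the class of $a$, and set $\ell=\dim\g_0$. The bilinear form $\psi$ below is given in \eqref{def:psi}.

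\begin{alphatheorem}[Theorems \ref{thm:algebra} and \ref{thm:PBW}]\label{A}
The formula
\[
[a]\,[b]=q^{\psi(\wt a,\ \theta^{-n}\wt b)}\,[a\,\rho^{-n}(b)],\qquad n\gg0,
\]
makes $\Ut$ an associative algebra. It has a PBW basis on $\ell$ generators.
\end{alphatheorem}

\begin{alphatheorem}[Theorems \ref{thm:algebra} and \ref{thm:faithful}]\label{B}
The group $\Br_\theta$ acts on $\Ut$ by algebra automorphisms $\TT_\beta$. An element acts trivially if and only if it is a power of $\bb$.
\end{alphatheorem}

\subsection{Classical limits and modules}

Like a quantum group, $\Ut$ has a commutative limit and a noncommutative limit at $q=1$.

\begin{alphatheorem}[Theorems \ref{thm:Poisson} and \ref{thm:limit}]\label{C}
The commutative limit of $\Ut$ is a Poisson structure on affine $\ell$-space which vanishes at the origin and has cotangent Lie algebra $\g_0$ there. The noncommutative limit is the enveloping algebra of $\g_0$ twisted by a scalar $2$-cocycle. It is $U(\g_0)$ if the center of $\g_0$ has dimension at most one.
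\end{alphatheorem}

Let $G$ be the simply connected group of $\g$, let $K=G^\theta$, and let $\F$ be an algebraic closure of $\C(q)$.

\begin{alphatheorem}[Theorem \ref{thm:modules}]\label{D}
Suppose that $\g_0$ is semisimple. Every simple $K$-module $V$ deforms to a simple $\Ut$-module $V_q$ over $\F$, and $\Br_\theta$ acts linearly on $V_q$ with
\[
\TT_\beta(xz)=\TT_\beta(x)\,\TT_\beta(z)\qquad(x\in\Ut,\ z\in V_q).
\]
Only powers of $\bb$ act by scalars on all the modules $V_q$.
\end{alphatheorem}

Theorem \ref{D} covers every entry of the table. For instance, the braid group of $G_{31}$ acts on a $q$-analogue of each simple module of a group of type $D_5\times A_3$.

\begin{alphatheorem}[Theorem \ref{thm:split}]\label{E}
For $m=2$, the algebra $\Ut$ is the split iquantum group with the distinguished parameter. We have $\Br_\theta=\Br$, and its generators act by the relative braid group symmetries of \cite{WZ23,WZ25}.
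\end{alphatheorem}

Three points are left open. We give no closed rank one formula on modules for $m>2$. We do not construct modules when $\g_0$ has a center. We expect the cocycle in Theorem \ref{C} to be trivial in all cases, but do not prove it.

\subsection{Related constructions}

In simply laced type, $\A$ is a generic derived Hall algebra \cite{HL15}. The idea that iquantum groups should come from making a derived category periodic is that of Lu and Wang \cite{LW21}. Formula \eqref{def:U} was suggested by Nakajima's passage from generic $q,t$-characters to those at a root of unity \cite{Na04}.

At the Poisson level, braid group actions on Stokes data are due to Boalch \cite{Bo02}; see \cite{BY15} for twisted Stokes data and \cite{Xu03} for Poisson structures on fixed loci. Sevostyanov \cite{Se11} attached $q$-$W$-algebras to Weyl group elements by Hamiltonian reduction. We expect them to be closely related to $\Ut$, but no such relation is used here.

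\subsection{Organization}

Section \ref{sec:prelim} collects what is needed about $\A$. The algebra $\Ut$ and its symmetries are constructed in Section \ref{sec:algebra}. Section \ref{sec:limit} treats classical limits and modules, and Section \ref{sec:faithful} computes the kernel of the action. The case $m=2$ is the subject of Section \ref{sec:split}.

\section{Preliminaries}\label{sec:prelim}

In this section we attach a periodic word to a stable grading, and we equip the bosonic extension with a filtration and an integral form adapted to that word.

Let $\g$ be a simple complex Lie algebra with Cartan subalgebra $\h$, Cartan matrix $(c_{ij})_{i,j\in\I}$, Chevalley generators $e_i^\pm$ and Weyl group $W$. Let $w_0$ be the longest element, $N$ its length, and $\alpha_{i^*}=-w_0\alpha_i$. Short roots have $(\alpha,\alpha)=2$. Put $d_i=(\alpha_i,\alpha_i)/2$ and $q_i=q^{d_i}$. The generators of both $W$ and $\Br$ are denoted by $s_i$. We use the rings
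\[
\K=\C(v),\qquad R=\C[v]_{(v-1)},\qquad\text{where } v=q^{1/2m}.
\]
The element $\hbar=q-q^{-1}$ is a uniformizer of $R$.

\subsection{Stable gradings and periodic words}\label{sec:stable}

Fix a diagram automorphism $\sigma$ and an element $\theta=w\sigma\in W\sigma$ of order $m$ such that
\begin{itemize}
\item $\theta$ has no nonzero fixed vector in $\h$;
\item $\theta u=e^{2\pi\sqrt{-1}/m}u$ for some $u\in\h$ lying on no root hyperplane.
\end{itemize}
Let $\beta\mapsto n_\beta$ be the Tits homomorphism $\Br\to G$, with $n_{s_i}=\exp(e_i^+)\exp(-e_i^-)\exp(e_i^+)$. Let $n_w$ be the image of the positive lift of $w$. We also write $\theta$ for the automorphism $\Ad(n_w)\sigma$ of $\g$ and of $G$. Up to conjugacy, these automorphisms are exactly those of the stable gradings, and $W_\theta$ is the centralizer of $\theta$ in $W$ \cite{RLYG12}.

After rescaling $u$ and conjugating by $W$, we may assume that $\operatorname{Re}u$ lies in the open dominant chamber $C$. As $t$ runs over $\mathbb R$, the point $\operatorname{Re}(e^{\sqrt{-1}t}u)$ passes through a sequence of chambers $y_rC$, $r\in\Z$, with $y_0=1$. It meets each root hyperplane once in every half-open interval of length $\pi$. Hence there are integers $M,M'$ with $mM'=2M$ and
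\[
y_{r+M}=y_rw_0,\qquad y_{r+M'}=w\,\sigma(y_r),
\]
and the lengths of any $M$ consecutive steps $y_{r-1}^{-1}y_r$ add up to $N$. Choose reduced words for the steps $r=1,\dots,M'$, and use $\sigma$ to obtain words for all the other steps. Their concatenation is a sequence $(i_k)_{k\in\Z}$ in $\I$, divided into \emph{blocks} by \emph{cuts} $\cdots<t_0=0<t_1<\cdots$. It satisfies the following conditions, with $\ell=2N/m$.
\begin{itemize}
\item[(W1)] The letters $i_k$ with $t_r<k\le t_{r+M}$ form a reduced word for $w_0$, for every $r$.
\item[(W2)] We have $i_{k+\ell}=\sigma(i_k)$ and $t_{r+M'}=t_r+\ell$.
\end{itemize}
We call this sequence the \emph{$\theta$-word}, and we set
\[
\bb=s_{i_1}\cdots s_{i_\ell}\,\sigma\in\Br\rtimes\langle\sigma\rangle .
\]
Since $\sigma^m=1$, conditions (W1) and (W2) give $\bb^m=\Delta^2$.

A sequence with cuts is \emph{admissible} if it satisfies (W1) and (W2) for some $M,M',\ell,\sigma$. Besides the $\theta$-word we use the \emph{standard} words. These are the reduced words for $w_0$ extended by $i_{k+N}=i_k^*$, with every integer a cut.

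\subsection{The bosonic extension}

The $\K$-algebra $\A$ has generators $f_{i,p}$, for $i\in\I$ and $p\in\Z$. For each \emph{level} $p$ they satisfy the quantum Serre relations, and for $p<p'$ they satisfy
\begin{equation}\label{boson}
f_{i,p}f_{j,p'}=q^{(-1)^{p'-p}(\alpha_i,\alpha_j)}f_{j,p'}f_{i,p}+\delta_{ij}\delta_{p',p+1}(1-q_i^{-2}).
\end{equation}
Our $q$ is the inverse of the one in \cite{KKOP24}. We grade $\A$ by $\wt f_{i,p}=(-1)^p\alpha_i$. Let $\A[p]$ be the subalgebra generated by level $p$, and let $D$ be the automorphism $f_{i,p}\mapsto f_{i,p+1}$. Diagram automorphisms act on the first index.

Write $a\ll b$ if, for some $p$, the element $a$ involves only levels $<p$ and $b$ only levels $>p$. By \eqref{boson}, homogeneous elements satisfy
\begin{equation}\label{far}
ab=q^{(\wt a,\wt b)}ba\qquad\text{if }a\ll b.
\end{equation}

Put $\kappa_i=q_i^{1/2}/(q_i-q_i^{-1})$. We use the following results of \cite{HL15,OP25,KKOP24,KKOP25}.

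\begin{itemize}
\item[(A1)] The map $E_i\mapsto\kappa_if_{i,p}$ is an isomorphism $\U^+\to\A[p]$. Multiplication in increasing order of levels is a linear isomorphism from the restricted tensor product $\bigotimes_p\A[p]$ onto $\A$.
\item[(A2)] The group $\Br$ acts on $\A$ by automorphisms $T_\beta$ commuting with $D$. Its generators act by $T_i^{\pm1}(f_{i,p})=f_{i,p\pm1}$ and, for $j\ne i$, by
\[
T_i(f_{j,p})=\kappa_i^{-c_{ij}}\sum_{r+s=-c_{ij}}(-q_i)^{-s}f_{i,p}^{(r)}f_{j,p}f_{i,p}^{(s)} .
\]
Reversing the order of the three factors gives $T_i^{-1}(f_{j,p})$.
\item[(A3)] For a reduced word $(i_1,\dots,i_N)$ of $w_0$, the elements $T_{i_1}\cdots T_{i_{k-1}}(\kappa_{i_k}f_{i_k,0})$ are the PBW root vectors of $\U^+=\A[0]$ defined by Lusztig's symmetries $T''_{i,+1}$. In particular $T_\Delta(f_{i,p})=f_{i^*,p+1}$.
\end{itemize}
The automorphism $\rho=T_{i_1}\cdots T_{i_\ell}\sigma$ attached to $\bb$ therefore satisfies
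\begin{equation}\label{rho}
\rho^m=D^2,\qquad \wt\rho(a)=\theta\,\wt a .
\end{equation}

\subsection{Root vectors and a filtration}

Given an admissible word, define $\gamma_k\in\Br$ for $k\in\Z$ by $\gamma_0=1$ and $\gamma_k=\gamma_{k-1}s_{i_k}$. Put
\[
x_k=T_{\gamma_{k-1}}(f_{i_k,0}),\qquad \mu_k=\wt x_k .
\]
Let $t$ be a cut. By (W1) and (A3), the $x_k$ with $t+pN<k\le t+(p+1)N$ form a system of rescaled PBW root vectors of $T_{\gamma_t}\A[p]$. So the ordered monomials $x^{\mathbf a}=\cdots x_0^{a_0}x_1^{a_1}\cdots$ form a basis of $\A$. The monomials supported on one side of a cut span a subalgebra, and hence so do those supported between two cuts. For the $\theta$-word we have $\rho(x_k)=x_{k+\ell}$, and for a standard word $D(x_k)=x_{k+N}$.

\begin{lemma}\label{lem:degree}
For an admissible word there are positive integers $\deg x_k=\deg x_{k+\ell}$ such that, for all $k<l$, the element
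\begin{equation}\label{comm}
x_kx_l-q^{(\mu_k,\mu_l)}x_lx_k
\end{equation}
is a combination of ordered monomials of degree less than $\deg x_k+\deg x_l$.
\end{lemma}

\begin{proof}
Let $y_r\in W$ be the image of $\gamma_{t_r}$, and put $h_r(x_k)=|\operatorname{ht}(y_r^{-1}\mu_k)|$. Then $h_{r+M}=h_r$ and $h_{r+M'}(x_{k+\ell})=h_r(x_k)$. Thus $h=\sum_{r\in\Z/M}h_r$ is invariant under $k\mapsto k+\ell$. Extend these functions additively to monomials.

Suppose first that $t_{r-1}<k\le t_r<l$. After applying $T_{\gamma_{t_r}}^{-1}$, the element $x_k$ lies in level $-1$. If $l>t_{r+M}$, then $x_l$ lies in a level $\ge1$, and \eqref{comm} vanishes by \eqref{far}. Otherwise \eqref{comm} involves only the $x_j$ with $t_{r-1}<j\le t_{r+M}$.

In the latter case let $r\le s<r+M$, and apply $T_{\gamma_{t_s}}^{-1}$. Each of these $x_j$ then lies in level $-1$ or $0$, and $h_s(x_j)$ is its length as a polynomial in the generators. Straightening by \eqref{boson} does not increase length. Hence every monomial in \eqref{comm} has $h_s\le h_s(x_kx_l)$. For $s=r$ the inequality is strict, because $x_k$ and $x_l$ lie in different levels and the leading terms cancel. So $h$ drops strictly.

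Suppose next that $k$ and $l$ lie in one block. By the Levendorskii--Soibelman formula \cite{LS91}, \eqref{comm} involves only the $x_j$ with $k<j<l$. On a block each $h_s$ is a linear function of the weight, so $h$ is preserved. Put $h'(x_k)=L^{k}$ for $1\le k\le\ell$ and extend periodically. For large $L$ the function $h'$ drops strictly in these relations.

Up to translation by $\ell$, only finitely many of the elements \eqref{comm} are nonzero. So $\deg=L'h+h'$ works for large $L'$.
\end{proof}

By induction on degree and on the number of inversions, any product of the $x_k$ equals a power of $q$ times the corresponding ordered monomial, plus terms of lower degree.

\subsection{The integral form and its linearization}

Let $\A_R$ be the $R$-span of the ordered monomials.

\begin{lemma}\label{lem:form}
The $R$-module $\A_R$ is a subalgebra. It is independent of the admissible word and stable under $\Br$, $D$ and $\sigma$. The quotient $P=\A_R/\hbar\A_R$ is the commutative polynomial ring in the $x_k$. The ideal $\fm\subset P$ generated by the $x_k$ is also independent of the word and stable under these symmetries.
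\end{lemma}

\begin{proof}
In a single level, the $R$-span of the rescaled PBW monomials is a subalgebra which is independent of the reduced word and commutative modulo $\hbar$ \cite[\S12]{DP93}. The ideal $\fm$ is spanned by products in which some factor lies in the augmentation ideal of its level. So neither $\A_R$ nor $\fm$ depends on the word, and both are stable under $D$ and $\sigma$. For a standard word with $i_1=i$, the map $T_i$ carries the root vectors of the shifted word $(i_{k+1})$ to those of $(i_k)$. This gives stability under $\Br$.

For a standard word, a suitable $T_\gamma$ reduces the pair $x_k,x_l$ with $k<l$ to one of three cases:
\begin{equation}\label{cases}
\begin{aligned}
l<k+N&:\ \text{two root vectors of }\A[0];\\
l=k+N&:\ \text{the pair }f_{i,0},\,f_{i,1};\\
l>k+N&:\ \text{a pair satisfying \eqref{far}.}
\end{aligned}
\end{equation}
In each case $x_kx_l-x_lx_k\in\hbar\A_R$. Together with Lemma \ref{lem:degree}, this proves the remaining claims.
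\end{proof}

Thus $P$ has the Poisson bracket $\{a,b\}=\hbar^{-1}(ab-ba)\bmod\hbar$. Let $\epsilon:P\to P/\fm=\C$ be the quotient map. Let $\omega$ be the involution $e_i^\pm\mapsto-e_i^\mp$ of $\g$.

Define a linear map $\xi:P\to\g$, vanishing on $\C+\fm^2$, as follows. If $x$ is in the augmentation ideal of $\A_R\cap\A[0]$, then $\xi(x)$ is the specialization at $q=1$ of $x/\hbar\in\U^+$. This lies in $\mathfrak n^+$, since monomials with two or more factors give $0$. Extend $\xi$ to the other levels by $\xi D=\omega\xi$.

\begin{lemma}\label{lem:xi}
We have $\xi T_\beta=\Ad(n_\beta)\xi$ for $\beta\in\Br$, and $\xi\sigma=\sigma\xi$. For $a,b\in\fm$,
\begin{equation}\label{eq:xi}
\sum_{p\in\Z}\epsilon\{a,D^{2p}b\}=0,\qquad
\sum_{p\in\Z}\xi\{a,D^{2p}b\}\equiv[\xi a,\xi b]\pmod{\h}.
\end{equation}
\end{lemma}

\begin{proof}
For a standard word we have $\xi(x_k)=d_{i_k}\Ad(n_{\gamma_{k-1}})e^+_{i_k}$. For $1\le k\le N$ this holds because $T''_{i,+1}$ specializes to $\Ad(n_{s_i})$. It then holds for all $k$, since $k\mapsto k+N$ applies $\omega$ to both sides. Comparing a standard word with its shift gives $\xi T_i=\Ad(n_{s_i})\xi$. The claim about $\sigma$ is clear.

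Both sums in \eqref{eq:xi} are finite, since $\{a,D^{2p}b\}\in\fm^2$ for large $|p|$ by \eqref{far}. Take first $a=x_k$ and $b=x_l$ for a standard word, and use \eqref{cases}.
\begin{itemize}
\item If $l\not\equiv k\pmod N$, then exactly one $p$ has $|l+2pN-k|<N$, and all other brackets lie in $\fm^2$. By equivariance the remaining bracket may be computed in $\A[0]$. There $\epsilon\{x,x'\}=0$ and $\xi\{x,x'\}=[\xi x,\xi x']$.
\item If $l\equiv k\pmod{2N}$, all brackets lie in $\fm^2$, and $[\xi a,\xi b]=0$.
\item If $l\equiv k+N\pmod{2N}$, the only brackets outside $\fm^2$ are $\{x_k,x_{k\pm N}\}\in\pm d_{i_k}+\fm^2$. Their contributions cancel, and $[\xi a,\xi b]\in\h$.
\end{itemize}
By the Leibniz rule, the first sum vanishes when $a$ or $b$ lies in $\fm^2$, so it vanishes identically. The Leibniz rule, this fact, and $\xi D^2=\xi$ then show that the second sum vanishes when $a$ or $b$ lies in $\fm^2$. This proves \eqref{eq:xi} in general.
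\end{proof}

\section{The twisted cocenter and its symmetries}\label{sec:algebra}

In this section we define the product on the space $\Ut$ of \eqref{def:U}, let $\Br_\theta$ act, and prove the PBW theorem. From now on $x_k$ refers to the $\theta$-word unless we say otherwise.

\subsection{The product}

By definition,
\begin{equation}\label{trace}
[ab]=[b\rho(a)],\qquad\text{and in particular}\quad[a]=[\rho(a)].
\end{equation}
As $1-\theta^{-1}$ is invertible, we may define
\begin{equation}\label{def:psi}
\psi(\lambda,\mu)=\big((1-\theta^{-1})^{-1}\lambda,\ \mu\big).
\end{equation}
On the root lattice it takes values in $\frac1m\Z$. It is invariant under every isometry commuting with $\theta$, and
\begin{equation}\label{psi}
\psi(\theta\lambda,\mu)=\psi(\lambda,\mu)+(\theta\lambda,\mu),\qquad
\psi(\lambda,\theta\mu)=\psi(\lambda,\mu)-(\lambda,\mu).
\end{equation}
For homogeneous $a,b\in\A$ put $\langle a,b\rangle=q^{\psi(\wt a,\wt b)}[ab]$, and extend bilinearly.

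\begin{theorem}\label{thm:algebra}
The rule $[a][b]=\langle a,\rho^{-n}b\rangle$, for $n\gg0$, is a well-defined associative product on $\Ut$ with unit $[1]$. The rule $\TT_\beta[a]=[T_\beta a]$ defines an action of $\Br_\theta$ on $\Ut$ by algebra automorphisms.
\end{theorem}

\begin{proof}
We may take all elements to be homogeneous. If $b\ll\rho(a_1)$, then \eqref{trace} and \eqref{far} give
\[
[a_1a_2b]=[a_2b\,\rho(a_1)]=q^{(\theta\wt a_1,\wt b)}[a_2\,\rho(a_1)\,b].
\]
If $b_1\ll a$, they give
\[
[ab_1b_2]=q^{-(\wt a,\wt b_1)}[b_1ab_2]=q^{-(\wt a,\wt b_1)}[ab_2\,\rho(b_1)].
\]
By \eqref{psi}, these two identities say that
\begin{align}
\langle a_1a_2,b\rangle&=\langle a_2\rho(a_1),b\rangle&&\text{if }b\ll\rho(a_1),\label{left}\\
\langle a,b_1b_2\rangle&=\langle a,b_2\rho(b_1)\rangle&&\text{if }b_1\ll a.\label{right}
\end{align}

By \eqref{rho}, any $a,b$ satisfy $\rho^{-j}b\ll a$ for all large $j$. Taking $b_2=1$ in \eqref{right} shows that $\langle a,\rho^{-n}b\rangle$ stabilizes, and that it has its stable value as soon as
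\begin{equation}\label{range}
\rho^{-j}b\ll a\quad\text{for all }j>n .
\end{equation}
By \eqref{left} and \eqref{right}, the stable value depends only on $[a]$ and $[b]$.

For associativity, replace $b$ and then $c$ by translates so far to the left that \eqref{range} holds with $n=0$ for the pairs $(a,b)$, $(b,c)$, $(ab,c)$ and $(a,bc)$. Both ways of multiplying $[a],[b],[c]$ then give
\[
q^{\psi(\wt a,\wt b)+\psi(\wt a,\wt c)+\psi(\wt b,\wt c)}[abc].
\]

Finally let $\beta\in\Br_\theta$. The automorphism $T_\beta$ commutes with $\rho$, so it preserves the subspace in \eqref{def:U}. It acts on weights by an isometry commuting with $\theta$, so it preserves $\psi$. Hence $\TT_\beta\langle a,\rho^{-n}b\rangle=\langle T_\beta a,\rho^{-n}T_\beta b\rangle$ for all $n$, and $\TT_\beta$ is multiplicative.
\end{proof}

\subsection{The PBW theorem}

Put $X_k=[x_k]$, so that $X_{k+\ell}=X_k$. For $\mathbf a\in\N^\ell$, let $X^{\mathbf a}=X_1^{a_1}\cdots X_\ell^{a_\ell}$, and give it the degree of $x^{\mathbf a}$. For a finitely supported $\mathbf a:\Z\to\N$, define $\overline{\mathbf a}\in\N^\ell$ by $\overline a_k=\sum_ja_{k+j\ell}$.

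Let $\Ut_R$ be the twisted cocenter of $\A_R$ over $R$. The proof of Theorem \ref{thm:algebra} makes it an $R$-algebra with an action of $\Br_\theta$, and $\Ut=\K\otimes_R\Ut_R$.

\begin{theorem}\label{thm:PBW}
The elements $X^{\mathbf a}$, $\mathbf a\in\N^\ell$, form an $R$-basis of $\Ut_R$, and $\Ut_R/\hbar\Ut_R=\C[X_1,\dots,X_\ell]$. For every finitely supported $\mathbf a:\Z\to\N$,
\begin{equation}\label{lead}
[x^{\mathbf a}]\in v^{\Z}X^{\overline{\mathbf a}}+(\text{terms of lower degree}).
\end{equation}
Moreover, $X_kX_l$ and $X_lX_k$ agree up to a power of $v$ and terms of lower degree.
\end{theorem}

\begin{proof}
Filter $\Ut_R$ by the images of the degree filtration of $\A_R$. By Lemma \ref{lem:degree}, any letter $x_k$ of a monomial can be brought to the far left or the far right, up to a power of $q$ and lower terms. By \eqref{trace}, it can then be replaced by $x_{k\pm\ell}$. So $[x^{\mathbf a}]$ is a power of $q$ times $[x^{\overline{\mathbf a}}]$, modulo lower terms.

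A product of the $X_k$ is a power of $v$ times the class of a product of translates of the corresponding $x_k$. By induction on degree we obtain \eqref{lead} and the last assertion, and we see that the $X^{\mathbf a}$ span $\Ut_R$.

For linear independence, observe that $\Ut_R$ is the zeroth Hochschild homology of $\A_R$ with coefficients in $\A_R$ twisted on one side by $\rho$. The Hochschild complex consists of free $R$-modules, and its reduction modulo $\hbar$ is the corresponding complex for the polynomial ring $P$. The homology of the latter is the Koszul homology of $P$ with respect to the elements
\[
x_k-\rho(x_k)=x_k-x_{k+\ell},\qquad k\in\Z .
\]
Together with $x_1,\dots,x_\ell$, these elements are free polynomial generators of $P$. Hence the homology is $\C[x_1,\dots,x_\ell]$ in degree $0$, and it vanishes in positive degrees.

The long exact sequence now shows that $\hbar$ acts injectively on $\Ut_R$, with cokernel $\C[X_1,\dots,X_\ell]$. The induced product on this cokernel is the usual one. A nontrivial $R$-linear relation among the $X^{\mathbf a}$ could be divided by a power of $\hbar$ so as to remain nontrivial in the cokernel, which is impossible.
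\end{proof}

\section{Classical limits and braid group actions on modules}\label{sec:limit}

In this section we identify the two specializations of $\Ut$ at $q=1$. We then deform the simple $K$-modules together with the action of $\Br_\theta$ on them.

\subsection{The commutative limit}

Write $\overline P=\Ut_R/\hbar\Ut_R$, and let $\overline\fm\subset\overline P$ be the image of $\fm$. By Lemma \ref{lem:xi}, $\xi\rho=\theta\xi$. Hence $\theta^m=1$ on $\g$ by \eqref{rho}, and the map $\sum_{j=0}^{m-1}\theta^j\xi$ descends to a linear map
\[
\overline\xi:\overline P\to\g_0 .
\]
For $\beta\in\Br_\theta$, the relation $\bb\beta\bb^{-1}=\beta$ gives $\theta(n_\beta)=n_\beta$. So $n_\beta\in K$, and $\overline\xi\,\TT_\beta=\Ad(n_\beta)\,\overline\xi$.

\begin{theorem}\label{thm:Poisson}
We have $\{\overline P,\overline P\}\subset\overline\fm$, and $\overline\xi$ induces an isomorphism of Lie algebras $\overline\fm/\overline\fm^2\to\g_0$.
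\end{theorem}

\begin{proof}
The vectors $\xi(x_k)$ with $1\le k\le2N$ comprise one root vector for each root, and $\theta$ shifts $k$ by $\ell$ modulo $2N$. Since $\h^\theta=0$, the vectors $\overline\xi(X_1),\dots,\overline\xi(X_\ell)$ form a basis of $\g_0$.

Let $a=x_k$ and $b=x_l$. For large $n$, up to powers of $v$, the product $X_kX_l$ is $[a\rho^{-n}(b)]$, and the product $X_lX_k$ is $[\rho^n(b)a]=[a\rho^{n+1}(b)]$. By \eqref{trace},
\[
[a\rho^j(b)]-[a\rho^{j+1}(b)]=[a\rho^j(b)-\rho^j(b)a].
\]
Sum over $|j|\le n$ and divide by $\hbar$. The powers of $v$ contribute only multiples of $X_kX_l$, so
\[
\{X_k,X_l\}\equiv\sum_{j\in\Z}\big[\{a,\rho^jb\}\big]
\equiv\sum_{j=0}^{m-1}\sum_{p\in\Z}\big[\{a,D^{2p}\rho^jb\}\big]\pmod{\overline\fm^2}.
\]
By \eqref{eq:xi}, the constant term vanishes. Since $\sum_j\theta^j$ kills $\h$, the second formula in \eqref{eq:xi} gives
\[
\overline\xi\{X_k,X_l\}=\sum_{j,j'=0}^{m-1}\theta^{j'}[\xi a,\theta^j\xi b]=[\overline\xi X_k,\overline\xi X_l].\qedhere
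\]
\end{proof}

\subsection{The noncommutative limit}

Put $Y_k=X_k/\hbar$, and let $\cU$ be the $R$-span of the ordered monomials $Y^{\mathbf a}$.

\begin{theorem}\label{thm:limit}
The $R$-module $\cU$ is a finitely presented subalgebra of $\Ut$, stable under $\Br_\theta$. There is a central extension $0\to\C c\to\mathfrak l\to\g_0\to0$ such that $\cU/\hbar\cU\cong U(\mathfrak l)/(c-1)$.

If the center of $\g_0$ has dimension at most one, then $\cU/\hbar\cU\cong U(\g_0)$. If $\g_0$ is semisimple, then $\TT_\beta$ specializes to $\Ad(n_\beta)$.
\end{theorem}

\begin{proof}
Let $J\subset\Ut_R$ be the preimage of $\overline\fm$. It is spanned by $\hbar$ and the $X^{\mathbf a}$ with $\mathbf a\ne0$. So $\hbar^{-1}J$ is spanned by $1$ and the elements $\hbar^{|\mathbf a|-1}Y^{\mathbf a}$ with $\mathbf a\ne0$, and it lies in $\cU$.

By Theorems \ref{thm:PBW} and \ref{thm:Poisson}, for suitable integers $e_{kl}$ we have
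\[
Y_lY_k-v^{e_{kl}}Y_kY_l\in\hbar^{-1}J,
\]
and this element has lower degree than $Y_kY_l$. By induction on degree, these finitely many relations straighten every word in the $Y_k$. So $\cU$ is a subalgebra and they present it. It is generated by $\hbar^{-1}J$, hence stable under $\Br_\theta$.

The image $\mathfrak l$ of $\hbar^{-1}J$ in $\cU/\hbar\cU$ has basis $c=1,Y_1,\dots,Y_\ell$. By Theorem \ref{thm:Poisson}, it is a Lie subalgebra, and $\hbar^{-1}x\mapsto\overline\xi(x)$ is an equivariant Lie algebra surjection $\mathfrak l\to\g_0$ with kernel $\C c$. Comparing PBW bases gives $\cU/\hbar\cU\cong U(\mathfrak l)/(c-1)$.

The Lie algebra $\g_0$ is reductive, so $H^2(\g_0,\C)$ is the exterior square of the dual of its center. This gives the splitting when the center has dimension at most one. If $\g_0$ is semisimple, the splitting $[\mathfrak l,\mathfrak l]\cong\g_0$ is unique, hence equivariant.
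\end{proof}

\subsection{Modules}

Let $R^h\subset\C[[v-1]]$ be the ring of power series algebraic over $\K$. It is a henselian discrete valuation ring, and we regard it as a subring of $\F$. The group $K$ is connected by Steinberg's theorem.

\begin{theorem}\label{thm:modules}
Suppose that $\g_0$ is semisimple, and let $V$ be a simple $K$-module.
\begin{enumerate}
\item There is an action of $\cU$ on $V^h=R^h\otimes V$ lifting the action of $U(\g_0)$. The module $V_q=\F\otimes_{R^h}V^h$ is simple.
\item There is a unique homomorphism $\Br_\theta\to SL(V^h)$, $\beta\mapsto\TT_\beta$, such that $\TT_\beta\equiv n_\beta\pmod\hbar$ and $\TT_\beta(xz)=\TT_\beta(x)\TT_\beta(z)$ for all $x\in\cU$ and $z\in V^h$.
\item If $\beta$ acts by a scalar on every $V_q$, then $\beta$ is a power of $\bb$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Since $\cU$ is free over $R$, the obstructions to lifting $V$ order by order in $\hbar$ lie in $H^2(\g_0,\End V)$. This group vanishes by Whitehead's lemma, so a lift exists over $\C[[v-1]]$. As $\cU$ is finitely presented, a lift is a solution of finitely many polynomial equations over $R$. By Artin approximation \cite{Ar69}, there is a solution over $R^h$ with the same reduction. By Burnside's theorem and Nakayama's lemma, $R^h\otimes\cU$ surjects onto $\End V^h$. Hence $V_q$ is simple.

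(2) By Theorem \ref{thm:limit}, $n_\beta$ is an isomorphism from $V$ to the reduction of the twist of $V^h$ by $\TT_\beta$. Since $H^1(\g_0,\End V)=0$, it lifts to an isomorphism over $\C[[v-1]]$. The equations for an intertwiner are linear, so by flatness it also lifts over $R^h$.

By the surjectivity in (1), this lift is unique up to a factor in $1+\hbar R^h$. This group is uniquely divisible, and $\det n_\beta=1$ because $K$ is connected and semisimple. So exactly one lift has determinant $1$. Call it $\TT_\beta$. Uniqueness gives $\TT_{\beta\beta'}=\TT_\beta\TT_{\beta'}$.

(3) For $x\in\cU$, the element $\TT_\beta(x)-x$ kills every $V_q$. If it were nonzero, division by a power of $\hbar$ would give a nonzero element of $U(\g_0)$ killing every simple $K$-module. This is impossible, since $K$ is connected. So $\beta$ acts trivially on $\Ut$, and Theorem \ref{thm:faithful} below applies.
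\end{proof}

\section{The kernel of the action}\label{sec:faithful}

In this section we complete the proof of Theorem \ref{B}. We first treat the action on $\A$, and then use the global basis to pass to the cocenter. Nothing here depends on Section \ref{sec:limit}.

\subsection{Faithfulness on the bosonic extension}

The faithfulness of the action on $\A$ has been studied by Kashiwara, Kim, Oh and Park. We include a short proof, without claiming the statement as new. Recall that $\Br$ is a lattice for the order in which $\alpha\preceq\beta$ means that $\alpha^{-1}\beta$ is a positive braid \cite{De72}.

\begin{lemma}\label{lem:faithful}
The group $\Br\rtimes\langle\sigma\rangle$ acts faithfully on $\A$.
\end{lemma}

\begin{proof}
Let $\A(1)$ be the subalgebra generated by the negative levels, and put $\A(\gamma)=T_\gamma\A(1)$. By (A2), $\gamma\preceq\gamma'$ implies $\A(\gamma)\subset\A(\gamma')$. For $i\ne j$, let $\Delta_{ij}$ be the half twist of the subgroup generated by $s_i$ and $s_j$. We claim that
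\begin{equation}\label{meet}
\A(s_i^{-1})\cap\A(s_j^{-1})=\A(\Delta_{ij}^{-1}).
\end{equation}

Take a standard word whose letters up to $i_0=i$ end with a reduced word for $\Delta_{ij}$. It gives $\A(1)=\A(\Delta_{ij}^{-1})\otimes\U^+_{ij}$, where $\U_{ij}^+$ is generated by $f_{i,-1}$ and $f_{j,-1}$. It also gives $\A(s_i^{-1})=\A(\Delta_{ij}^{-1})\otimes H_i$, where $H_i$ is spanned by the PBW monomials not involving the last root vector $f_{i,-1}$. By \cite[38.1.6]{Lus93}, $H_i$ is the kernel of the skew derivation ${}_ir$ on $\U_{ij}^+$. The same holds for $j$, and $H_i\cap H_j=\K$ by \cite[1.2.15]{Lus93}. This proves \eqref{meet}.

Fix $z\in\A$ and let $S=\{\gamma\mid z\in\A(\gamma)\}$. This set is closed upwards, and we show that it is closed under meets. Let $\alpha,\beta\in S$ have a common upper bound $\gamma$. We use induction on the length of $(\alpha\wedge\beta)^{-1}\gamma$.

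If $\gamma$ equals $\alpha$ or $\beta$, there is nothing to prove. Otherwise $\alpha\preceq\gamma s_i^{-1}$ and $\beta\preceq\gamma s_j^{-1}$ for some $i,j$. If $i=j$, replace $\gamma$ by $\gamma s_i^{-1}$. If $i\ne j$, then
\[
\delta=\gamma s_i^{-1}\wedge\gamma s_j^{-1}=\gamma\Delta_{ij}^{-1}
\]
lies in $S$ by \eqref{meet}, and $\alpha\wedge\beta\preceq\delta$. Induction with the upper bound $\gamma s_i^{-1}$ gives $\alpha\wedge\delta\in S$. Induction with the upper bound $\gamma s_j^{-1}$ then gives $\alpha\wedge\beta=(\alpha\wedge\delta)\wedge\beta\in S$.

Now suppose that $T_\beta\sigma^p$ is the identity. Then $\A(\beta)=\A(1)$, so $\A(\beta\wedge1)=\A(1)$. If $\beta\wedge1\neq1$, then $\beta\wedge1\preceq s_i^{-1}$ for some $i$. This gives $f_{i,-1}\in\A(s_i^{-1})$, that is, $f_{i,0}\in\A(1)$, which is false. So $\beta\succeq1$. The same argument applies to $\beta^{-1}$. Hence $\beta=1$, and then $\sigma^p=1$.
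\end{proof}

\subsection{Leading terms of global basis elements}

The \emph{bar involution} of $\A$ is the $\C$-algebra anti-automorphism which inverts $v$ and fixes each $f_{i,p}$. By (A2) it commutes with $\Br$, so it fixes each $x_k$. By Lemma \ref{lem:degree}, a unique multiple $x^{(\mathbf a)}\in q^{\Z/2}x^{\mathbf a}$ is bar-invariant modulo terms of lower degree. We need one more result from \cite{KKOP24,KKOP25}.
\begin{itemize}
\item[(A4)] The normalized global basis of $\A$ is bar-invariant, contains the $f_{i,p}$, and is permuted by $\Br$. It can be indexed as $\{G(\mathbf a)\}$ so that
\[
G(\mathbf a)\in x^{(\mathbf a)}+\sum_{\mathbf a'\ne\mathbf a}q\Z[q]\,x^{(\mathbf a')}.
\]
\end{itemize}
In those papers $q$ is inverted and monomials are written in the opposite order. Applying the bar involution gives the form stated here.

\begin{lemma}\label{lem:top}
We have $[G(\mathbf a)]\in v^\Z X^{\overline{\mathbf a}}+(\text{terms of lower degree})$.
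\end{lemma}

\begin{proof}
Since $G(\mathbf a)$ is bar-invariant, so are the coefficients of its monomials $x^{(\mathbf a')}$ of top degree. No nonzero element of $q\Z[q]$ is bar-invariant. So $x^{(\mathbf a)}$ is the only monomial of top degree, and \eqref{lead} applies.
\end{proof}

\begin{theorem}\label{thm:faithful}
An element $\beta\in\Br_\theta$ acts trivially on $\Ut$ if and only if it is a power of $\bb$.
\end{theorem}

\begin{proof}
Powers of $\bb$ act trivially by \eqref{trace}. Conversely, suppose that $\TT_\beta$ is the identity.

By (A4), each $x_k$ is a global basis element, and $T_\beta(x_k)=G(\mathbf a)$ for some $\mathbf a$. We have $[G(\mathbf a)]=X_k$. By Lemma \ref{lem:top} and Theorem \ref{thm:PBW}, $X^{\overline{\mathbf a}}=X_k$. So $\mathbf a$ has a single entry $1$, at some $k'\equiv k\pmod\ell$, and $T_\beta(x_k)=x_{k'}$.

Each $f_{i,0}$ is one of the $x_k$. Hence there are integers $p_i$ with $T_\beta(f_{i,0})=\rho^{p_i}(f_{i,0})$. Since $T_\beta$ commutes with $\rho$,
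\[
T_\beta^n(f_{i,0})=\rho^{np_i}(f_{i,0})\qquad(n\ge0).
\]
If $p_i\ne p_j$, then \eqref{far} with $n\gg0$ shows that $f_{i,0}$ and $f_{j,0}$ commute up to a scalar. This fails when $c_{ij}<0$. As the Dynkin diagram is connected, all the $p_i$ are equal to one integer $p$.

Thus $T_\beta$ and $\rho^p$ agree on $\A[0]$. Both commute with $D$, so they agree on $\A$. By Lemma \ref{lem:faithful}, $\beta=\bb^p$.
\end{proof}

\section{Relation with split iquantum groups}\label{sec:split}

In this section $m=2$. Then $\theta=-1$ on $\h$ and $\sigma(i)=i^*$. We have $\bb=\Delta\sigma$, $\rho=D$, $\Br_\theta=\Br$ and $\psi(\lambda,\mu)=(\lambda,\mu)/2$.

Let $\Ui$ be the split iquantum group with the distinguished parameter. It is the subalgebra of the quantum group $\U$ generated by
\[
B_i=F_i-q_i^{-2}E_iK_i^{-1},\qquad i\in\I .
\]
We recall the symmetry $\TT'_{i,-1}$ from \cite[\S2]{WZ25}. It fixes $B_i$. For $j\ne i$ and $c=c_{ij}$, it sends $B_j$ to $b_{-c}$, where $b_{-1}=0$, $b_0=B_j$, and
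\begin{equation}\label{WZ}
B_ib_n-q_i^{-c-2n}b_nB_i=[n+1]_i\,b_{n+1}+q_i^{-c-2n}[c+n-1]_i\,b_{n-1}.
\end{equation}

\begin{theorem}\label{thm:split}
There is an algebra isomorphism $\Ui\to\Ut$ with $B_i\mapsto[f_{i,0}]/(q_i^{-1}-q_i)$. It carries $\TT'_{i,-1}$ to $\TT_{s_i}^{-1}$.
\end{theorem}

\begin{proof}
Let ${}_ir$ and $r_i$ be the skew derivations of \cite[1.2.13]{Lus93}, acting on $\U^-$ with the generators $F_j$ and on $\A[0]$ with the generators $f_{j,0}$. For $a\in\A[0]$ of weight $\mu$, relation \eqref{boson} gives
\begin{align*}
f_{i,1}a&=q^{(\alpha_i,\mu)}af_{i,1}+(1-q_i^2)\,{}_ir(a),\\
af_{i,-1}&=q^{(\alpha_i,\mu)}f_{i,-1}a+(1-q_i^2)\,r_i(a).
\end{align*}
By \eqref{range} we have $[f_{i,0}][a]=q^{-(\alpha_i,\mu)/2}[f_{i,1}a]$ and $[a][f_{i,0}]=q^{-(\alpha_i,\mu)/2}[af_{i,-1}]$. By \eqref{trace} we have $[af_{i,1}]=[f_{i,0}a]$ and $[f_{i,-1}a]=[af_{i,0}]$.

Define a linear map $\iota:\U^-\to\Ut$ by
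\[
\iota(F_{j_1}\cdots F_{j_n})=q^{(\mu,\mu)/4}\prod_{s=1}^n(-q_{j_s}^{-1}\kappa_{j_s})\ [f_{j_1,0}\cdots f_{j_n,0}],\qquad\mu=\textstyle\sum_s\alpha_{j_s}.
\]
It is bijective by Theorem \ref{thm:PBW}, since $\ell=N$. We have $\iota(F_i)=[f_{i,0}]/(q_i^{-1}-q_i)$, and the formulas above become
\begin{equation}\label{star}
\iota(F_i)\iota(y)=\iota\Big(F_iy-\frac{{}_ir(y)}{q_i-q_i^{-1}}\Big),\qquad
\iota(y)\iota(F_i)=\iota\Big(yF_i-\frac{r_i(y)}{q_i-q_i^{-1}}\Big).
\end{equation}
In particular, the elements $\iota(F_i)$ generate $\Ut$.

These are the star product formulas for $\Ui$ of Kolb and Yakimov \cite{KY20}, as we now recall. Take the subalgebra of $\U$ generated by all $F_j$, $E_jK_j^{-1}$ and $K_j^{-2}$. Its quotient by the left ideal generated by the $E_jK_j^{-1}$ and $K_j^{-2}$ is $\U^-$. Since
\[
E_iK_i^{-1}F_j=q^{(\alpha_i,\alpha_j)}F_jE_iK_i^{-1}+\delta_{ij}\,q_i^2\,\frac{1-K_i^{-2}}{q_i-q_i^{-1}},
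\]
the element $B_i$ acts on this quotient as $F_i-(q_i-q_i^{-1})^{-1}{}_ir$. By the PBW theorem for $\Ui$ \cite[\S6]{Ko14}, this makes $\U^-$ a free $\Ui$-module of rank one. So $\Ui$ and $\Ut$ are isomorphic to the same subalgebra of $\End\U^-$, with $B_i$ corresponding to $\iota(F_i)$.

It remains to compare the symmetries. The automorphism $\TT_{s_i}^{-1}$ fixes $\iota(F_i)$, because $[f_{i,-1}]=[f_{i,0}]$. For $j\ne i$, define $z_n\in\U^-$ by $z_{-1}=0$, $z_0=F_j$ and
\[
[n+1]_i\,z_{n+1}=F_iz_n-q_i^{-c-2n}z_nF_i .
\]
Induction on $n$, with the identity $[c+2n]_i+[n]_i[c+n-1]_i=[n+1]_i[c+n]_i$, gives
\[
{}_ir(z_n)=0,\qquad r_i(z_n)=(q_i-q_i^{-1})[c+n-1]_i\,z_{n-1}.
\]
By \eqref{star}, the elements $\iota(z_n)$ satisfy the recursion \eqref{WZ}. Hence $\TT'_{i,-1}(B_j)$ corresponds to $\iota(z_{-c})$, where
\[
z_{-c}=\sum_{r+s=-c}(-q_i)^rF_i^{(s)}F_jF_i^{(r)} .
\]
The weights $s_i\alpha_j$ and $\alpha_j$ have the same length, so (A2) gives $\iota(z_{-c})=\TT_{s_i}^{-1}\iota(F_j)$.
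\end{proof}

\end{document}
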